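\documentclass[12pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\K{\mathcal{K}}
\def\J{\mathcal{J}}
\def\W{\mathcal{W}}
\def\N{\mathcal{N}}
\def\Per{\mathcal{P}}
\def\LL{\mathscr{L}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title{Square-root gaps between irrational zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that consecutive odd integers $k\leq s$ with $\zeta(k)$ irrational are $O(\sqrt{s\log s})$ apart, and that the odd zeta values in any substantially longer window span a rational vector space of large dimension. The same holds for the non-critical values of a real Dirichlet $L$-function.
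\end{abstract}
\maketitle

\section{Introduction}\label{S1}

The numbers $\zeta(3),\zeta(5),\zeta(7),\ldots$ are, up to normalization, the Borel regulators of $\QQ$, and all of them are expected to be irrational. Ap\'ery \cite{Ap} proved this for $\zeta(3)$. Kerr \cite{Ke} turned that proof into a criterion for the irrationality of the limit of a higher normal function, with a view to higher weights, but the examples there stop at weight $3$. The next case, $\zeta(5)$, was settled only this year, by Fauzan \cite{Fa} (see also \cite{Da}). For large weights, the known results concern many values at once. Ball and Rivoal \cite{BR} showed that the odd zeta values up to $\zeta(s)$ span a $\QQ$-vector space of dimension $\gg\log s$, and Fischler \cite{Fi2} raised this to $\gg\sqrt{s/\log s}$. Following \cite{FSZ,LY}, it is proved in \cite{FLSZ} that $\gg\sqrt{s\log\log s/\log s}$ of them are irrational.

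Much less is known about \emph{where} the irrational values lie. Zudilin \cite{Z1} proved that for each odd $b$, one of $\zeta(b+2),\zeta(b+4),\ldots,\zeta(8b-1)$ is irrational. Fischler \cite{Fi1} studied linear independence in still longer windows, and Davidson \cite{Da} has recently treated the particular windows $[7,13]$, $[9,21]$ and $[15,41]$. We have found no result in the literature which guarantees an irrational value in every window $[s,s+o(s)]$.

In this paper, we bring the length of the window down to the square root of its position, up to a logarithm. The results for $\zeta$ are as follows (see Theorems \ref{thall} and \ref{thalmost} and Corollary \ref{cormom}):
\begin{itemize}[leftmargin={*}]
\item for every sufficiently large $s$, there is an odd $k$ with
\[ s\leq k\leq s+300\sqrt{s\log s}\qquad\text{and}\qquad\zeta(k)\notin\QQ ;\]
\item for \emph{every} window $[x,x+H]\subset[2,s]$, the span of $1$ and the odd zeta values in the window has dimension
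\[ \gg\;\min\left\{\frac{H^2}{s\log s},\;\frac{H}{(s\log^2 s)^{1/3}}\right\};\]
\item if $H/(s\log s)^{1/3}\to\infty$, then all but $o(s)$ of these windows contain an odd $k$ with $\zeta(k)\notin\QQ$; and the fourth powers of the gaps between such $k\leq s$ have sum $O(s^2\log^2 s)$.
\end{itemize}
All three follow from a single explicit inequality, Theorem \ref{thmain}, which applies to any real Dirichlet character and is uniform in the modulus.

The functions behind the proof are Hurwitz zeta functions. (The series $\sum_{a\geq0}\zeta(k,a+1)\lambda^a=(\zeta(k)-\mathrm{Li}_k(\lambda))/(1-\lambda)$ is a polylogarithmic analogue of the normal function in \cite{Ke}.) Their Taylor coefficients at integers are zeta values minus harmonic sums. So if the zeta values in a window of length $H$ near $s$ are rational, we have analytic functions with rational jets of order about $H$ at the integers of $[-n,n]$, and may attempt an extrapolation in the manner of Gelfond. The obstacle is that the harmonic sums have denominators of size roughly $e^{sn}$, whereas only about $Hn$ zeros are available to offset them.

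To remove these denominators, we sum over $|y|>n$ a kernel
\[ F(t,y)=\sum_k R_k(t)\,(t-y)^{-k}\]
which has no pole at $t=y$ whenever $y$ is an integer in $[-n,n]$. With $k$ confined to the window, this can be arranged by polynomials $R_k$ of degree about $sn/H$, and the denominators then drop to $\exp(O(\frac{sn}{H}\log s))$. However, $F$ now depends on about $sn$ parameters, far more than $Hn$ zeros can determine, and the zero estimate fails. The key observation is that $(t-y)^jF$ has the same regularity property, with all weights lowered by $j$. One kernel therefore produces many auxiliary functions, and $s/H$ of them have enough zeros between them. What remains is the requirement $Hn\gg\frac{sn}{H}\log s$, whence the square root.

Several ingredients are borrowed. The use of Siegel's lemma for odd zeta values, and the discovery that denominators can be made to grow like $s^n$ rather than $e^{sn}$, are due to Fischler \cite{Fi2}; Lemma \ref{lemden} is a variant of his estimate. Summation over several lattices, which we need only for the second term of the minimum above, goes back to Zudilin and Sprang \cite{Z2,Sp} and was developed in \cite{FSZ,LY}. Treating the values of a Hurwitz zeta function at many integers as rational data is the starting point of \cite{Fa}, and is close in spirit to \cite{CDT}. Our zero estimate is a difference analogue of Shidlovsky's lemma, applied to an extremal subspace as in \cite{PW}. A difference equation and sumsets also appear in Li's work \cite{Li} on Chowla--Milnor spaces, where it is the conductor that grows.\footnote{An appendix to \cite{Li} takes as an external input a general theorem on Dirichlet $L$-values. We have not seen that theorem, and neither use it nor compare with it.}

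We do not obtain bounded gaps, a positive density, or the irrationality of any individual value such as $\zeta(7)$; the limits of the method are described in \S\ref{SS5.4}. No effort has been made to optimize constants. The preparatory \S\ref{S2} involves no hypothesis on zeta values. The basic inequality is proved in \S\ref{S3}, and its applications occupy \S\S\ref{S4}--\ref{S5}.

We write $[u^l]\varphi$ for a Taylor coefficient, and $R[t_0,\ldots,t_e]$ for the divided difference of order $e$ of a polynomial $R$. Nodes may coincide, and $b^{(e)}$ denotes the node $b$ repeated $e$ times. We put $\sgn(0)=0$.

\section{Clearing the poles}\label{S2}

Fix a real Dirichlet character $\chi$ modulo $N\geq1$, and call an integer $k\geq2$ \emph{non-critical} if $\chi(-1)=(-1)^{k+1}$. For $N=1$ we have $L(k,\chi)=\zeta(k)$, and non-critical means odd. Given a finite set $\W\subset\ZZ_{\geq2}$, put
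\[ d(\W):=\dim_\QQ\,\mathrm{span}_\QQ\big(\{1\}\cup\{L(k,\chi)\mid k\in\W\text{ non-critical}\}\big).\]

\begin{defn}\label{defframe}
A \emph{frame of height $s$} consists of nonempty finite sets of integers $\K\subset[2,s]$ and $\J\subset\ZZ_{\geq0}$ with $\min\K-\max\J\geq2$, together with an integer $1\leq\sigma\leq s$. Its set of \emph{weights} is
\[ \W:=\{k-j+l\mid k\in\K,\ j\in\J,\ 0\leq l<\sigma\},\]
and we write $P:=|\K|$, $J:=|\J|$.
\end{defn}

For the rest of this section, fix a frame and an integer $Q\geq1$. The constructions below also depend on a large integer $n$ divisible by $4$. In \S\S\ref{S2}--\ref{S3}, the symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ with all other data fixed.

For $1\leq D\leq Q$ let $Y_D:=\frac{1}{ND}\ZZ$, and let $\chi_D(y):=\chi(NDy)$, a function of period $1$ on $Y_D$. For $2\leq k\leq s$ define the meromorphic function
\begin{equation}\label{eqf}
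f_{D,k}(t):=\sum_{y\in Y_D,\ |y|>n}\frac{\sgn(y)\,\chi_D(y)}{(t-y)^k}.
\end{equation}
It is holomorphic on the closed disk $|t|\leq n$, where it is bounded by $2\zeta(2)(NQ)^s$. Shifting $y$ by $1$ gives
\begin{equation}\label{eqdiff}
f_{D,k}(t+1)-f_{D,k}(t)=r_{D,k}(t):=\sum_{y}\frac{\chi_D(y)}{(t-y)^k},
\end{equation}
with the last sum over the points of $Y_D$ in $(n-1,n]\cup[-n-1,-n)$.

The complete sum $z_{D,k}(u):=\sum_{y\in Y_D\setminus\{0\}}\sgn(y)\chi_D(y)(u-y)^{-k}$ involves only non-critical values. Indeed, expanding in $u$ and pairing $y$ with $-y$, we find
\begin{equation}\label{eqz}
z_{D,k}(u)=2(-1)^k\sum_{\substack{l\geq0\\ k+l\text{ non-critical}}}\binom{k+l-1}{l}(ND)^{k+l}L(k+l,\chi)\,u^l.
\end{equation}
If $a\in\ZZ$ and $|a|\leq n$, then $\sgn(y)=\sgn(y-a)$ for $|y|>n$, so that
\begin{equation}\label{eqloc}
f_{D,k}(a+u)=z_{D,k}(u)-\sum_{b\in Y_D,\ |b|\leq n}\frac{\sgn(b-a)\,\chi_D(b)}{(a+u-b)^k}.
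\end{equation}

Let $E$ be the $\QQ$-vector space of dimension $QP$ with coordinates indexed by $(D,k)\in\{1,\ldots,Q\}\times\K$. To a vector of polynomials $R=(R_{D,k})\in E[t]$ we attach the $J$ auxiliary functions
\begin{equation}\label{eqG}
G_j(t):=\sum_{D,k}R_{D,k}(t)\,f_{D,k-j}(t)\qquad(j\in\J).
\end{equation}

\begin{defn}
We say $R$ is \emph{clear} if $\sum_{k\in\K}R_{D,k}(t)(t-b)^{-k}$ is regular at $t=b$, for every $D$ and every $b\in Y_D\cap[-n,n]$.
\end{defn}

The index $j$ does not occur in this definition. Nevertheless, it eliminates the harmonic sums from all the $G_j$ at once.

\begin{lem}\label{lemtaylor}
If $R$ is clear, then for $j\in\J$, $l\geq0$ and integers $|a|\leq n$,
\[ [u^l]\,G_j(a+u)=[u^l]\sum_{D,k}R_{D,k}(a+u)\,z_{D,k-j}(u)\;-\;S_{j,a,l}(R),\]
where
\[ S_{j,a,l}(R):=\sum_{D,k}\ \sum_{b\in Y_D,\ |b|\leq n}\sgn(b-a)\,\chi_D(b)\,R_{D,k}\big[b^{(k-j)},a^{(l+1)}\big].\]
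\end{lem}

\begin{proof}
Insert \eqref{eqloc} into \eqref{eqG}. The term indexed by $(D,b)$ involves
\[ \sum_k R_{D,k}(t)(t-b)^{j-k}=(t-b)^j\sum_kR_{D,k}(t)(t-b)^{-k}\]
at $t=a+u$. As $j\geq0$ and $R$ is clear, this is a polynomial, hence equal to the sum of the polynomial parts of its terms. The polynomial part of $R_{D,k}(t)(t-b)^{j-k}$ is $R_{D,k}[b^{(k-j)},t]$, whose $l$th Taylor coefficient at $a$ is $R_{D,k}[b^{(k-j)},a^{(l+1)}]$.
\end{proof}

To control these divided differences we use the basis $B_{D,i}(t):=\binom{NDt}{i}$ of $\QQ[t]$. Set
\[ \Delta_M:=\gcd\big(M!,\ \lcm(1,\ldots,M)^{2s}\big).\]

\begin{lem}\label{lemden}
Let $M$ be sufficiently large in terms of $N,Q,s$, and let $D\leq Q$, $i\leq M$.
\begin{enumerate}[label=(\alph*)]
\item $\Delta_M\leq(30NQs)^M$, and $|B_{D,i}(t)|\leq(30NQs)^M$ for $|t|\leq M$.
\item If $e\leq2s$ and $t_0,\ldots,t_e\in Y_D\cap[-M,M]$, then $\Delta_M\,B_{D,i}[t_0,\ldots,t_e]$ is an integer of absolute value at most $(30NQs)^M$.
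\end{enumerate}
\end{lem}

\begin{proof}
The substitution $x=NDt$ multiplies a divided difference by $(ND)^e$, and reduces us to $p(x)=\binom{x}{i}$ and integer nodes in $[-X,X]$, where $X:=NQM$.

Since $M!\,p\in\ZZ[x]$, the divided differences of $M!\,p$ at integers are integers. On the other hand, any integer-valued polynomial $q$ of degree $\leq M$ can be written as $\sum_{h\leq M}c_h\binom{x-y}{h}$ with $c_h\in\ZZ$, for any $y\in\ZZ$. Then $q[y,x]=\sum_{h\geq1}\frac{c_h}{h}\binom{x-y-1}{h-1}$, so $\lcm(1,\ldots,M)\,q[y,x]$ is again integer-valued in $x$. Iterating $e$ times, we see that $\lcm(1,\ldots,M)^e$ also clears the denominator of $p[x_0,\ldots,x_e]$. Hence so does $\Delta_M$.

A prime $\ell\leq M/2s$ contributes at most $2s\log M$ to $\log\Delta_M$, and a prime $M/2s<\ell\leq M$ contributes at most $M\frac{\log\ell}{\ell-1}$. By the Prime Number Theorem,
\[ \log\Delta_M\leq M\big(1+\log 2s+o(1)\big)\qquad(M\to\infty).\]
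For complex $|x|\leq X+1$ we have $|p(x)|\leq\binom{X+M}{M}\leq(2\mathrm{e}NQ)^M$. Cauchy's formula on $|x|=X+1$ therefore bounds $|p[x_0,\ldots,x_e]|$ by $(X+1)(2\mathrm{e}NQ)^M$. All the estimates now follow from $4\mathrm{e}^2<30$.
\end{proof}

We turn to the zero estimate. Let $\tau$ be the shift $t\mapsto t+1$, and $\Per$ the field of $\tau$-invariant meromorphic functions on $\CC$. The function $t$ is transcendental over $\Per$, since a relation would give a nonzero complex polynomial vanishing on some $t_0+\ZZ$.

\begin{lem}\label{lemind}
The functions $1$ and $f_{D,k}$ $(1\leq D\leq Q$, $2\leq k\leq s)$ are linearly independent over $\Per(t)$.
\end{lem}

\begin{proof}
Otherwise, take a relation $\sum c_{D,k}f_{D,k}=g$ over $\Per(t)$ with as few nonzero $c_{D,k}$ as possible, one of them equal to $1$. Applying $\tau-1$ and using \eqref{eqdiff} gives the shorter relation $\sum(\tau c_{D,k}-c_{D,k})f_{D,k}\in\Per(t)$. Thus all $c_{D,k}$ lie in $\Per$, and
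\[ \sum c_{D,k}\,r_{D,k}=\tau g-g\quad\text{in }\Per(t).\]
Fix $k$ with some $c_{D,k}\neq0$, let $D$ be the largest such index, and put $\beta:=\frac{1}{ND}+\ZZ$. Expand both sides in partial fractions over $\Per$, and add up the coefficients of $(t-y)^{-k}$ for $y\in\beta$. On the right the sum telescopes to $0$. On the left, note that $\beta\subset Y_{D'}$ only if $D\mid D'$, so the sum is $2c_{D,k}\chi(1)\neq0$.
\end{proof}

\begin{defn}
A \emph{system of local conditions} is a family $\N=(\N_\beta)_{\beta\in\QQ/\ZZ}$ of $\QQ[[u]]$-submodules of $E[[u]]$ of finite codimension, all but finitely many of them equal to $E[[u]]$. We say $R\in E[t]$ \emph{satisfies} $\N$ if $R(b+u)\in\N_{b+\ZZ}$ for every rational $b\in[-n,n]$. For a subspace $U\subseteq E$, put
\[ \lambda_\beta(U):=\dim_\QQ\frac{U[[u]]}{U[[u]]\cap\N_\beta},\qquad\lambda(U):=\sum_\beta\lambda_\beta(U)\;\leq\;\lambda(E).\]
\end{defn}

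Write $U_R$ for the smallest subspace of $E$ with $R\in U_R[t]$.

\begin{thm}\label{thzero}
Given $\N$, there is a constant $C$, independent of $n$, $m$ and $R$, with the following property. Suppose that $R\in E[t]$ is nonzero of degree $\leq m$ and satisfies $\N$, and that every $G_j$ vanishes to order $\geq\sigma$ at every integer $a$ with $|a|\leq n/4$. Then
\[ 2n\,\lambda(U_R)+\tfrac12J\sigma n\;\leq\;(\dim U_R+J)\,m+C.\]
\end{thm}

\begin{proof}
Let $\rho:=\dim U_R$ and $T:=\rho+J\leq QP+J$. The coordinates $R^{(1)},\ldots,R^{(\rho)}$ of $R$ in a basis of $U_R$ are $\QQ$-linearly independent polynomials. Consider the row vector
\[ \varphi:=\big(R^{(1)},\ldots,R^{(\rho)},(G_j)_{j\in\J}\big)\]
and the determinant $W(t)$ with rows $\varphi,\tau\varphi,\ldots,\tau^{T-1}\varphi$.

We first show that $W\not\equiv0$. If $W\equiv0$, then over the field of meromorphic functions, some $\tau^i\varphi$ with $i<T$ lies in the span of the preceding rows. That span is then a proper $\tau$-stable subspace containing $\varphi$. Its reduced echelon basis is $\tau$-invariant, so the entries of $\varphi$ are linearly dependent over $\Per$:
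\[ \sum_jc_jG_j+\sum_\nu c'_\nu R^{(\nu)}=0.\]
The $R^{(\nu)}$ remain independent over $\Per$, so some $c_j\neq0$. The coefficient of $f_{D,e}$ in $\sum c_jG_j$ is the coefficient of $w^e$ in
\[ \Big(\sum_jc_jw^{-j}\Big)\Big(\sum_kR_{D,k}(t)\,w^k\Big)\in\Per[t][w^{\pm1}].\]
This product is nonzero for some $D$, contradicting Lemma \ref{lemind}.

Next, $W$ is a rational function. Each $R_{D,k}$ is a constant linear combination of the $R^{(\nu)}$. So by a column operation we may replace the entries $G_j(t+i)$ by
\[ G_j(t+i)-\sum_{D,k}R_{D,k}(t+i)f_{D,k-j}(t)=\sum_{D,k}R_{D,k}(t+i)\sum_{h=0}^{i-1}r_{D,k-j}(t+h).\]
The functions $r_{D,k-j}(t+h)$ occurring here vanish at infinity, and have a common denominator of degree $O(1)$. Hence $W$ has at most $Tm+O(1)$ zeros in $\CC$, counted with multiplicity.

Finally, we count zeros using the original matrix. Let $b\in[-n,n-T]$ be rational, with class $\beta$. All entries are holomorphic at $b$. The vectors $R(b+i+u)$, $0\leq i<T$, lie in a submodule of $U_R[[u]]$ of colength $\lambda_\beta(U_R)$. So every $\rho\times\rho$ minor of the first $\rho$ columns vanishes at $b$ to at least this order. If moreover $b$ is an integer in $[-\frac n4,\frac n4-T]$, then every $J\times J$ minor of the last $J$ columns vanishes at $b$ to order $\geq J\sigma$. By Laplace expansion, $W$ has at least
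\[ (2n-T)\,\lambda(U_R)+(\tfrac n2-T)\,J\sigma\]
zeros. Comparing the two counts gives the result.
\end{proof}

\section{The basic inequality}\label{S3}

Our main result says that a large frame cannot have its $L$-values in a small $\QQ$-vector space.

\begin{thm}\label{thmain}
For every frame of height $s$, with set of weights $\W$, and every integer $Q\geq1$,
\begin{equation}\label{eqmain}
QPJ\sigma^2\;\leq\;900\,\big(NQ^2s+d(\W)\,J\sigma\big)^2\,\log(30NQs).
\end{equation}
\end{thm}

\subsection{Proof of Theorem \ref{thmain}}
Write $d:=d(\W)$ and
\begin{gather*}
\Lambda:=NQ^2s+dJ\sigma,\qquad\eta:=\frac{\Lambda}{J\sigma}\geq1,\\
\mu_0:=\frac{2\Lambda}{QP}\geq2,\qquad h:=\mu_0\log(30NQs).
\end{gather*}
Suppose that \eqref{eqmain} is false. In this notation, that means
\begin{equation}\label{eqhyp}
\sigma>450\,\eta h.
\end{equation}
In particular $\sigma>450\mu_0\geq900$, and $\sigma_0:=\lfloor\sigma/4\rfloor\geq\sigma/5$.

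\subsubsection*{Step 1: The local conditions}
Choose a basis $\theta_0=1,\theta_1,\ldots,\theta_{d-1}$ of the space defining $d(\W)$. By \eqref{eqz}, for $k\in\K$ and $j\in\J$ we may write
\[ z_{D,k-j}(u)\equiv\sum_{\nu=0}^{d-1}\theta_\nu\,z^\nu_{D,k-j}(u)\pmod{u^\sigma},\]
with $z^\nu_{D,k-j}\in\QQ[u]$ independent of $n$. Let $\N_\beta$ consist of the vectors $(\psi_{D,k}(u))\in E[[u]]$ such that
\begin{enumerate}[label=(\roman*)]
\item $\sum_k\psi_{D,k}(u)\,u^{s-k}\equiv0\pmod{u^s}$, for each $D$ with $\beta\subset Y_D$; and
\item if $\beta=\ZZ$, then $\sum_{D,k}\psi_{D,k}(u)\,z^\nu_{D,k-j}(u)\equiv0\pmod{u^\sigma}$, for all $j\in\J$ and $1\leq\nu<d$.
\end{enumerate}
These are $\QQ[[u]]$-submodules. Since $Y_D/\ZZ$ has $ND$ elements,
\begin{equation}\label{eqlam}
\lambda(E)\leq s\sum_{D\leq Q}ND+(d-1)J\sigma\leq\Lambda-J\sigma.
\end{equation}

For $j\in\J$, $l<\sigma$ and integers $|a|\leq n$, define a $\QQ$-linear form on $E[t]$ by
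\[ g_{j,a,l}(R):=[u^l]\sum_{D,k}R_{D,k}(a+u)\,z^0_{D,k-j}(u)-S_{j,a,l}(R).\]
If $R$ satisfies $\N$, then $R$ is clear by (i), while (ii) removes $\theta_1,\ldots,\theta_{d-1}$ from the formula of Lemma \ref{lemtaylor}. Thus
\begin{equation}\label{eqrat}
[u^l]\,G_j(a+u)=g_{j,a,l}(R)\in\QQ .
\end{equation}

We choose the degree of $R$ so that no subspace of $E$ can obstruct the zero estimate. Put
\begin{equation}\label{eqmu}
\mu:=\min_{0\neq U\subseteq E}\frac{2\lambda(U)+\frac14J\sigma}{\dim U},
\end{equation}
and let $U_0$ attain the minimum (the quotient takes only finitely many values). Taking $U=E$ and using \eqref{eqlam} shows that $\mu\leq\mu_0$. Set $m:=\lfloor\mu n\rfloor$ and $M:=\lceil\mu_0n\rceil\geq\max\{m,n\}$.

\subsubsection*{Step 2: The auxiliary kernel}
We look for $R$ in the form
\[ R_{D,k}=\sum_{i=0}^mx_{D,k,i}\,B_{D,i},\qquad x_{D,k,i}\in\ZZ .\]
There are $QP(m+1)\leq2\Lambda n+O(1)$ unknowns, on which we impose the following linear equations:
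\begin{enumerate}[label=(\Alph*)]
\item $R(t)\in U_0$ for $t=0,1,\ldots,m$, which is equivalent to $R\in U_0[t]$;
\item $R$ satisfies $\N$;
\item $g_{j,a,l}(R)=0$ for $j\in\J$, $l<\sigma_0$ and integers $|a|\leq n/4$.
\end{enumerate}
Each class $\beta$ has at most $2n+1$ points in $[-n,n]$. So the rational solutions form a space of dimension at least
\[ (m+1)\dim U_0-(2n+1)\lambda(U_0)-J\sigma_0(\tfrac n2+1)\;\geq\;\tfrac18J\sigma n-O(1),\]
where we used $\mu\dim U_0=2\lambda(U_0)+\frac14J\sigma$.

Each of the equations (A)--(C), and each form $g_{j,a,l}$ with $l<\sigma$, is a combination of $O(n)$ divided differences of the $R_{D,k}$, of order $<2s$ and with nodes in $Y_D\cap[-M,M]$. The coefficients of these combinations belong to a finite set of rational numbers independent of $n$; let $A$ be a common denominator. By Lemma \ref{lemden}, multiplication by $A\Delta_M$ turns all of them into linear forms in the $x_{D,k,i}$ with integer coefficients of size at most $e^{hn+o(n)}$.

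Recall Siegel's lemma \cite[Lemma 2.9.1]{BG}, applied to a maximal independent set of equations: a homogeneous system in $p$ unknowns, with integer coefficients bounded by $B\geq1$ and a solution space of dimension at least $q\geq1$, has a nonzero integer solution bounded by $(pB)^{p/q}$. Here $p/q\leq16\eta+o(1)$. We obtain $R\neq0$ satisfying (A)--(C), with
\begin{equation}\label{eqx}
\max|x_{D,k,i}|\leq e^{16\eta hn+o(n)}.
\end{equation}

\subsubsection*{Step 3: Extrapolation}
By \eqref{eqx}, Lemma \ref{lemden}(a) and the boundedness of the $f_{D,k}$,
\[ \max_{|t|=n}|G_j(t)|\leq e^{(16\eta+1)hn+o(n)}.\]
Put $Z(t):=\prod_{a\in\ZZ,\,|a|\leq n/4}(t-a)$. By (C) and \eqref{eqrat}, $G_j/Z^{\sigma_0}$ is holomorphic on $|t|\leq n$. Each of the $\frac n2+1$ factors of $Z$ has modulus at least $\frac{3n}{4}$ on $|t|=n$, and at most $\frac n2+1$ on $|t|\leq\frac n4+1$. Since $\frac12\sigma_0\log\frac32>\frac{\sigma}{25}$, the maximum principle gives
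\[ \max_{|t|\leq\frac n4+1}|G_j(t)|\leq e^{(16\eta+1)hn-\sigma n/25+o(n)}.\]

Now let $l<\sigma$, and let $a$ be an integer with $|a|\leq n/4$. By \eqref{eqrat} and Cauchy's inequality on $|t-a|=1$, the integer $A\Delta_M\,g_{j,a,l}(R)$ has absolute value at most
\[ e^{(16\eta+2)hn-\sigma n/25+o(n)}.\]
By \eqref{eqhyp} we have $(16\eta+2)h\leq18\eta h<\sigma/25$, so this integer is zero for large $n$. In other words, each $G_j$ vanishes at these points to order at least $\sigma$, and not merely $\sigma_0$.

\subsubsection*{Step 4: Too many zeros}
Theorem \ref{thzero} now applies, and yields
\[ 2n\lambda(U_R)+\tfrac12J\sigma n\leq\mu n\dim U_R+J\mu n+C.\]
Whatever the subspace $U_R$ may be, \eqref{eqmu} gives $\mu\dim U_R\leq2\lambda(U_R)+\frac14J\sigma$. Hence $\frac14J\sigma n\leq J\mu n+C$. Letting $n\to\infty$, we get $\sigma\leq4\mu\leq4\mu_0$, contrary to \eqref{eqhyp}. \qed

\subsection{Frames of rational values}
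From now on we abbreviate $\LL:=\log(30Ns)$. For statements about irrationality, the case $Q=1$ is all that we need.

\begin{cor}\label{corrat}
If a frame of height $s$ has $d(\W)=1$, then
\[ P\sigma\cdot\min\{J\sigma,\,Ns\}\leq8100\,N^2s^2\LL.\]
\end{cor}

\begin{proof}
Discarding elements of $\J$, we may assume $J\leq\lceil Ns/\sigma\rceil$ without changing the left-hand side. Then $J\sigma\leq2Ns$, and \eqref{eqmain} with $Q=1$ gives $PJ\sigma^2\leq900(3Ns)^2\LL$.
\end{proof}

\section{Short windows}\label{S4}

A \emph{window of length $H$} is a set $[x,x+H]\cap\ZZ$, with $x\geq2$ and $H\geq1$ integers. We call it \emph{rational} if $L(k,\chi)\in\QQ$ for all its non-critical elements $k$. To apply \S\ref{S3}, it remains to fit frames inside windows.

\begin{thm}\label{thall}
Let $I\subset[2,s]$ be a window of length $H$.
\begin{enumerate}[label=(\alph*)]
\item If $H\geq270\sqrt{Ns\LL}$, then $L(k,\chi)\notin\QQ$ for some non-critical $k\in I$.
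\item For any $H$, we have
\[ d(I)\geq\min\left\{\frac{H^2}{72900\,Ns\LL},\ \frac{H}{1800\,(Ns\LL^2)^{1/3}}\right\}.\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $I$ begin at $x$, and put $p:=\lfloor H/3\rfloor+1>H/3$ and $d:=d(I)\leq s$. For each $1\leq J\leq p$, the data
\[ \K=\{x+J-1,\ldots,x+J+p-2\},\qquad\J=\{0,\ldots,J-1\},\qquad\sigma=p\]
form a frame of height $s$ with $P=p$. Its weights lie in $[x,x+3(p-1)]$, hence in $I$.

(a) If $d=1$, take $J=p$. Corollary \ref{corrat} gives $p^2\min\{p^2,Ns\}\leq8100N^2s^2\LL$. Whichever term is the minimum, $p^2\leq8100Ns\LL$, and so $H<270\sqrt{Ns\LL}$.

(b) Suppose first that $dp\leq Ns$. We claim that $d\geq p^2/(8100Ns\LL)$, which gives the first bound. Put $J:=\lceil Ns/(dp)\rceil$, so that $Ns\leq dJp\leq2Ns$. If $J>p$, then $p^2<Ns$ and the claim is trivial. If $J\leq p$, then \eqref{eqmain} with $Q=1$ gives
\[ Ns\,p^2/d\leq Jp^3\leq900\,(3Ns)^2\LL,\]
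as claimed.

If instead $dp>Ns$, take $J=1$ and $Q:=\lfloor\sqrt{dp/(Ns)}\rfloor$. Then $NQ^2s\leq dp$, and $Q\leq s$ implies $\log(30NQs)\leq2\LL$. So \eqref{eqmain} gives
\[ \tfrac12\sqrt{dp/(Ns)}\;p^3\leq900\,(2dp)^2\cdot2\LL,\]
that is, $(p/d)^{3/2}\leq14400\sqrt{Ns}\,\LL$. As $14400^{2/3}<600$, the second bound follows.
\end{proof}

Nothing requires $\K$ to be an interval. By drawing it from many windows at once, we can bound the number of rational windows that are too short for Theorem \ref{thall}.

\begin{thm}\label{thalmost}
The number of rational windows of length $H$ in $[2,s]$ is at most
\[ 64800\,\LL\cdot\max\left\{\frac{N^2s^2}{H^3},\ \frac{Ns}{H}\right\}.\]
\end{thm}

\begin{proof}
Let $X$ be the set of their left endpoints, assumed nonempty. Take $\sigma=J=\lfloor H/2\rfloor+1$, $\J=\{0,\ldots,J-1\}$ and $\K=X+J-1$. Every weight of this frame lies in $[x,x+H]$ for some $x\in X$, so $d(\W)=1$. Corollary \ref{corrat} gives $|X|\,\sigma\min\{\sigma^2,Ns\}\leq8100N^2s^2\LL$, and $\sigma>H/2$.
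\end{proof}

\begin{cor}\label{cormom}
Let $k_1<k_2<\cdots$ be the non-critical integers with $L(k_i,\chi)\notin\QQ$. Then, with a constant depending only on $N$,
\[ \sum_{k_{i+1}\leq s}(k_{i+1}-k_i)^4\ll s^2\log^2s.\]
\end{cor}

\begin{proof}
A gap of size in $[2H+2,4H+2)$ contains at least $H$ rational windows of length $H$. By Theorem \ref{thalmost}, there are $O((s^2H^{-4}+sH^{-2})\log s)$ such gaps, and they contribute $O((s^2+sH^2)\log s)$ to the sum. Add these estimates for $H=1,2,4,\ldots$; by Theorem \ref{thall}(a), we may stop at $H=O(\sqrt{s\log s})$. The gaps of size less than $4$ contribute $O(s)$.
\end{proof}

\section{Examples and limitations}\label{S5}

\subsection{$N=1$}
For large $s$, the integer $H=\lfloor300\sqrt{s\log s}\rfloor$ exceeds $270\sqrt{(s+H)\log(30(s+H))}$. So Theorem \ref{thall}(a), applied in $[2,s+H]$, gives the first statement of \S\ref{S1}. The others are Theorem \ref{thall}(b), Theorem \ref{thalmost} and Corollary \ref{cormom}. For instance, if $0<\epsilon\leq\frac16$, every window of length $\lceil s^{1/2+\epsilon}\rceil$ in $[2,s]$ contains $\gg s^{2\epsilon}/\log s$ linearly independent odd zeta values, once $s$ is large in terms of $\epsilon$.

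The local bounds also have global consequences, to be compared with \cite{Fi2,FLSZ}. For the single window $[2,s]$, Theorem \ref{thall}(b) gives dimension $\gg(s/\log s)^{2/3}$. With $H=\lceil100(s\LL)^{1/3}\rceil$ and $s$ large, Theorem \ref{thalmost} shows that at least $s/2$ windows of length $H$ are not rational. As each $k$ lies in at most $H+1$ of them, $\gg s^{2/3}/(\log s)^{1/3}$ of the odd zeta values up to $s$ are irrational.

\subsection{$N=4$}
For the odd character modulo $4$, the non-critical values are the numbers $\beta(k)=\sum_{m\geq0}(-1)^m(2m+1)^{-k}$ with $k$ even. The first is Catalan's constant, which is among the near-examples of \cite{Ke} and whose irrationality is proved in \cite{OA}. By Theorem \ref{thall}(a), every window in $[2,s]$ of length at least $540\sqrt{s\log(120s)}$ contains an even $k$ with $\beta(k)\notin\QQ$.

\subsection{Residue classes}
Frames can also be fitted inside periodic sets. Let $q\leq s/4$ and $H$ be integers with
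\[ 800\sqrt{Nq\LL}\leq H<q;\]
such $H$ exist as soon as $q$ is a large multiple of $N\LL$. We claim that for every $c\in\ZZ$ there is a non-critical $k\in[s/2,s]$, congruent modulo $q$ to one of $c,c+1,\ldots,c+H$, with $L(k,\chi)\notin\QQ$.

Indeed, choose $x\equiv c\pmod q$ in $[\frac s2,\frac s2+q)$. Put $p=\lfloor H/3\rfloor+1\leq q$ and $T=\lfloor s/4q\rfloor\geq s/8q$, and take
\[ \J=\{iq+j\mid0\leq i<T,\ 0\leq j<p\},\quad\K=x+\max\J+\J,\quad\sigma=p.\]
Since $\max\J-\J=\J$, the weights are the numbers $x+j+j'+l$ with $j,j'\in\J$ and $0\leq l<p$. They lie in $[s/2,s]$ and in the prescribed classes. If the claim failed, then Corollary \ref{corrat} with $P=J=Tp$ would give $Tp^2\leq8100Ns\LL$. But then $H<3p\leq3\sqrt{64800Nq\LL}<800\sqrt{Nq\LL}$.

\subsection{Shorter windows?}\label{SS5.4}
The exponent $\frac12$ depends on having many auxiliary functions. With $J=1$, Corollary \ref{corrat} would only bound the length of a rational window by $O(s^{2/3}(\log s)^{1/3})$, for fixed $N$.

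On the other hand, no choice of frame and of $Q$ improves on this exponent. A frame whose weights lie in a window of length $H$ has $P,\sigma\leq H+1$. If $P\sigma\leq Ns$, then
\[ QPJ\sigma^2\leq NQ^2s\cdot J\sigma\leq(NQ^2s+J\sigma)^2,\]
so \eqref{eqmain} holds for trivial reasons. In terms of the proof, clearing poles of order $s$ with $P$ weights uses polynomials of degree about $Nsn/P$, and the $\sigma n$ zeros of each auxiliary function no longer outnumber this degree. Windows shorter than $\sqrt s$, and individual values in particular, will require a different way of removing the denominators.

\begin{thebibliography}{FLSZ}

\bibitem[Ap]{Ap} R. Ap\'ery, \emph{Irrationalit\'e de $\zeta(2)$ et $\zeta(3)$}, Ast\'erisque 61 (1979), 11--13.

\bibitem[BR]{BR} K. Ball and T. Rivoal, \emph{Irrationalit\'e d'une infinit\'e de valeurs de la fonction z\^eta aux entiers impairs}, Invent. Math. 146 (2001), 193--207.

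\bibitem[BG]{BG} E. Bombieri and W. Gubler, ``Heights in Diophantine geometry'', Cambridge Univ. Press, Cambridge, 2006.

\bibitem[CDT]{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{The linear independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$}, arXiv:2408.15403.

\bibitem[Da]{Da} M. Davidson, \emph{The irrationality of $\zeta(5)$ and finite windows of odd zeta values}, arXiv:2612.06858.

\bibitem[Fa]{Fa} Fauzan, \emph{$\zeta(5)$ is irrational}, preprint, 17 September 2026.

\bibitem[Fi1]{Fi1} S. Fischler, \emph{Distribution of irrational zeta values}, Bull. Soc. Math. France 145 (2017), no. 3, 381--409.

\bibitem[Fi2]{Fi2} S. Fischler, \emph{Linear independence of odd zeta values using Siegel's lemma}, arXiv:2109.10136.

\bibitem[FLSZ]{FLSZ} S. Fischler, L. Lai, J. Sprang and W. Zudilin, \emph{Many more odd zeta values are irrational}, arXiv:2611.16156.

\bibitem[FSZ]{FSZ} S. Fischler, J. Sprang and W. Zudilin, \emph{Many odd zeta values are irrational}, Compos. Math. 155 (2019), 938--952.

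\bibitem[Ke]{Ke} M. Kerr, \emph{Motivic irrationality proofs}, arXiv:1708.03836.

\bibitem[LY]{LY} L. Lai and P. Yu, \emph{A note on the number of irrational odd zeta values}, Compos. Math. 156 (2020), 1699--1717.

\bibitem[Li]{Li} J. Li, \emph{Dimension and irrationality in Chowla--Milnor spaces}, arXiv:2612.44802.

\bibitem[OA]{OA} OpenAI, \emph{Catalan's constant is irrational}, preprint, 24 September 2026, at github.com/openai/math.

\bibitem[PW]{PW} P. Philippon and M. Waldschmidt, \emph{Formes lin\'eaires de logarithmes sur les groupes alg\'ebriques commutatifs}, Illinois J. Math. 32 (1988), 281--314.

\bibitem[Sp]{Sp} J. Sprang, \emph{Infinitely many odd zeta values are irrational. By elementary means}, arXiv:1802.09410.

\bibitem[Z1]{Z1} W. Zudilin, \emph{Irrationality of values of the Riemann zeta function}, Izv. Math. 66 (2002), no. 3, 489--542.

\bibitem[Z2]{Z2} W. Zudilin, \emph{One of the odd zeta values from $\zeta(5)$ to $\zeta(25)$ is irrational. By elementary means}, SIGMA 14 (2018), Paper 028, 8 pp.

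\end{thebibliography}
\end{document}
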